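\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\wb}{\overline{w}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\medskip\noindent\emph{Proof of #1:}}
\newcommand{\hd}[1]{\smallskip\noindent\textbf{#1}}

\title{A Tournament with Sch\"utte's Property and Few Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a tournament on $k^{3/2+o(1)}2^k$ vertices in which any $k$ vertices are beaten by a common vertex. This improves the bound $O(k^2 2^k)$ that Erd\H{o}s obtained for Sch\"utte's problem in 1963. As a consequence, there are tournaments on $m$ vertices with domination number at least $\log_2 m-(\frac32+o(1))\log_2\log_2 m$.
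\end{abstract}

\section{Introduction}

A vertex $u$ of a tournament \emph{dominates} a set $S$ if $u\to v$ for all $v\in S$. A tournament on at least $k$ vertices has \emph{Sch\"utte's property} $S_k$ if each set of $k$ vertices is dominated by some vertex. All logarithms are to base 2. Our main result is this.

\begin{theo}\label{theo:main}
Let $k$ be sufficiently large, $q=\lceil \log^2 k\rceil$ and $R=\left\lceil \frac{\log k}{2\log q}\right\rceil$. There is a tournament with property $S_k$ on $N(k)=(q^{3R+11}+3R)\,2^k$ vertices.
\end{theo}

\noindent
The number of vertices is easy to estimate.

\begin{prop}\label{prop:size}
$N(k)=O\bigl(k^{3/2}(\log k)^{28}\,2^k\bigr)$.
\end{prop}

\noindent
Sch\"utte's problem asks for the least order $f(k)$ of a tournament with property $S_k$.

\begin{coro}\label{coro:f}
$f(k)\le k^{3/2+o(1)}\,2^k$.
\end{coro}

\noindent
Erd\H{o}s \cite{E} used a uniformly random tournament to prove $f(k)\le(\ln 2+o(1))k^22^k$, and Szekeres and Szekeres \cite{SS} proved $f(k)\ge (k+2)2^{k-1}-1$. These have remained the best published bounds; see \cite{J} for a recent account. Graham and Spencer \cite{GS} gave explicit examples of order $O(k^24^k)$. Corollary \ref{coro:f} shows that the uniformly random tournament is not optimal, even up to a constant factor, and it reduces the gap between the bounds from a factor of order $k$ to $k^{1/2+o(1)}$. It does not determine the order of $f(k)$, and our construction is again probabilistic.

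The result can also be phrased in terms of the \emph{domination number}, the least size of a vertex set $S$ such that every vertex outside $S$ is beaten by a member of $S$. Property $S_k$ says that this number exceeds $k$. The property survives the addition of new vertices that lose to all old ones. Taking the largest $k$ with $N(k)\le m$ therefore gives the next statement, for which Erd\H{o}s's bound yields the constant $2$ in place of $\frac32$.

\begin{coro}
There are tournaments on $m$ vertices whose domination number is at least $\log m-(\frac32+o(1))\log\log m$.
\end{coro}

\section{Constructing a Tournament with Property $S_k$ and Few Vertices}

We assume that $k$ is large, and \emph{whp} means with probability tending to 1 as $k\to\infty$. Put $n=q^{2R}$. Then
\[
k\le n<q^2k,\qquad R^2=o(q),\qquad \log n=o(q).
\]
Vector spaces are over $\FF$ and carry the standard scalar product. Subsets of a finite set are identified with their incidence vectors. A \emph{dependency} of a family of vectors is a subfamily with sum zero, and the \emph{nullity} of the family is the dimension of its space of dependencies. Deleting a vector lowers the nullity by at most one.

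The factor $k^2$ in Erd\H{o}s's bound pays for a union bound over $2^{\Theta(k^2)}$ sets $S$. Most of our vertices lie in large blocks, each a vector space on which dominating $S$ amounts to solving a linear system. Which of these systems are solvable will depend on only $k^{3/2+o(1)}$ bits of information about $S$, unless $S$ is degenerate in some way. The remaining vertices are designed so that any such degeneracy raises their chance of dominating $S$ enough for the ordinary union bound.

Three ingredients are standard. Covering by solutions of linear systems underlies the finite geometry constructions of covering designs \cite{GKP}. The lists $U_\nu$ below are a random, nested form of rank extractors \cite{GR,FG}. Proposition \ref{prop:char} uses the usual passage from small bias to near-independence \cite{NN}.

\pf{Theorem \ref{theo:main}}
We describe a random tournament. All choices are independent, and uniform unless we say otherwise.

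\hd{Kinds and labels.}
Fix a complete $q$-ary tree of height $2R$, whose vertices we call \emph{nodes}. Its $n$ leaves have height 0, and $j^{(i)}$ denotes the ancestor of height $i$ of a leaf $j$. There are $3R+1$ \emph{kinds} of vertices, each with a \emph{weight} $w$:
\[
w(A_t)=0,\quad w(B_t)=q^t\quad(1\le t\le R),\qquad w(C_r)=q^{R+1}\quad(0\le r\le R).
\]
The kinds $A_t$ form \emph{family} $A$ and the kinds $B_t$ form family $B$. Given a kind $\kappa\in\{A_t,B_t\}$, put
\[
e_r=(1+w(\kappa))\,q^{r+3}\quad(t\le r\le R),\qquad e_{R+1}=(1+w(\kappa))\,q^{R+6}.
\]
A \emph{label} of kind $\kappa$ is a tuple $\ell=(\kappa,j,a_t,\dots,a_{R+1})$, where $j$ is a leaf and $a_r\in\{0,1\}^{e_r}$. Its \emph{index} is $t$. For $t\le r\le R+1$ its \emph{$r$-prefix} is $\ell|_r=(\kappa,j,a_t,\dots,a_r)$; thus $\ell|_{R+1}=\ell$. A kind has at most $2^{2e_r}$ different $r$-prefixes. An object with leaf $j$ is said to lie \emph{below} each of the nodes $j^{(0)},\dots,j^{(2R)}$.

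For each pair of distinct labels choose bits $\tau(\ell,\ell')$ and $\tau(\ell',\ell)$ at random subject to $\tau(\ell,\ell')+\tau(\ell',\ell)=1$. Put $\tau(\ell,\ell)=0$.

\hd{Vectors.}
Let $F$ be the direct sum of the following spaces, where $1\le s\le R$:
\begin{itemize}
\item a space $F_{r,\nu}$ of dimension $q^{s+4}$ for each node $\nu$ of height $2s$ and each $1\le r\le s$;
\item a space $G_s$ of dimension $k^3$.
\end{itemize}
We say that these summands have \emph{stage} $s$. Let $P_s$ be the projection onto the summands of stage at most $s$, with $P_0=0$. For $1\le r\le R$ and a leaf $j$ put
\[
V_r(A,j)=\bigoplus_{s=r}^R F_{r,j^{(2s)}},\qquad V_r(B,j)=G_r .
\]
For each $r$-prefix $p$ with $r\le R$, of family $\cF$ and with leaf $j$, choose a random vector $\phi(p)\in V_r(\cF,j)$. For a label $\ell$ of index $t$ let $\Phi(\ell)=\sum_{r=t}^R\phi(\ell|_r)$. Note that $P_s\Phi(\ell)$ is zero if $t>s$ and is determined by $\ell|_s$ otherwise.

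For $0\le s\le R$ let
\[
\Delta_s=q^{2R-s+5},\qquad d_s=\max(0,k-\Delta_s).
\]
Write $\Delta=\Delta_R=q^{R+5}$ and $d=d_R=k-\Delta$, and observe that $d_0=0$. At each node of height $2R-2s$, where $1\le s\le R$, choose $d_s-d_{s-1}$ random vectors of $P_sF$. For a node $\nu$ of height $2R-2s$ let $U_\nu$ be the list of the $d_s$ vectors chosen at $\nu$ and its ancestors. The list of the root is empty. For a leaf $j$ and $y\in\FF^d$, let $U_jy$ be the linear combination of $U_j$ with coefficients $y$.

\hd{Vertices.}
A vertex $v$ of family $A$ or $B$ is \emph{labelled}: it carries a label $\ell_v$ of its kind and a vector $Y_v\in F$. We put $\Phi_v=\Phi(\ell_v)$. The vertices of the kinds $C_r$ are \emph{unlabelled}, and for them we put $\Phi_v=Y_v=0$.
\begin{itemize}
\item For each leaf $j$ draw $q^{R+11}2^{\Delta}$ random labels of kind $A_1$ with leaf $j$. Each draw gives $2^d$ vertices with that label, one for each $y\in\FF^d$, with vector $U_jy$.
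\item Each of the kinds $A_2,\dots,A_R,B_1,\dots,B_R$ has $2^k$ vertices. Each of these receives a random label of its kind and a random vector of $F$.
\item Each kind $C_r$ has $2^k$ vertices. Such a vertex $v$ receives a random set $J_v$ of $q^{R-1}$ nodes of height $r$, and a random bit $g_v(p)$ for every prefix $p$, labels included. It \emph{watches} the leaves below the nodes of $J_v$.
\end{itemize}
This makes $N(k)$ vertices in total.

\hd{Arcs.}
For a label $\ell$ with leaf $j$ and index $t$, a vector $Y\in F$ and a vertex $v$, define
\[
b(\ell,Y;v)=
\begin{cases}
\ip{Y}{\Phi_v}+\ip{Y_v}{\Phi(\ell)}+\tau(\ell,\ell_v)&\text{if $v$ is labelled,}\\
g_v(\ell|_r)&\text{if $v$ has kind $C_r$, $r\ge t$, and $v$ watches $j$,}\\
g_v(\ell)&\text{otherwise.}
\end{cases}
\]
We orient the pairs in three rounds.
\begin{enumerate}
\item If $u$ is labelled and $v$ does not carry the same label, let $u\to v$ if $b(\ell_u,Y_u;v)=0$, and $v\to u$ otherwise. This is consistent when both are labelled, since $b(\ell_u,Y_u;v)+b(\ell_v,Y_v;u)=1$. Orient all other pairs by fair coins.
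\item Whenever $u$ has kind $C_r$, $v$ has kind $A_{r+1}$ and $u$ watches the leaf of $v$, with probability $\frac12$ overwrite their arc by $u\to v$.
\item Reverse each arc $u\to v$ with $w(u)>w(v)$ with probability $(w(u)-w(v))/k$.
\end{enumerate}
Every weight $w$ is at most $q^{R+1}\le k/2$, so
\begin{equation}\label{eq:weights}
(1-w/k)^k\ge 4^{-w}\qquad\text{and}\qquad 1+w/k\ge 2^{w/k}.
\end{equation}

Let $S$ be a $k$-set of vertices and let $\kappa\ne A_1$ be a kind. Imagine adding one more vertex of kind $\kappa$, with fresh random choices for the vertex and its arcs, and let $p_\kappa(S)$ be the probability that it dominates $S$. This number is a function of $\phi$, $\tau$ and the data carried by the vertices of $S$. Call $S$ \emph{hard} if $p_\kappa(S)<k^32^{-k}$ for all $\kappa\neq A_1$.

\begin{prop}\label{prop:easy}
Whp every $k$-set that is not hard is dominated by some vertex.
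\end{prop}

\begin{prop}\label{prop:hard}
Whp every hard $k$-set is dominated by a vertex of kind $A_1$.
\end{prop}

\noindent
Together these show that the tournament whp has property $S_k$. \hfill$\qed$

\pf{Proposition \ref{prop:easy}}
This is Erd\H{o}s's argument. Fix $S$ and $\kappa\ne A_1$, and condition on $\phi$, $\tau$ and the data of the vertices of $S$. At least $2^{k-1}$ vertices of kind $\kappa$ lie outside $S$, and they dominate $S$ independently with probability $p_\kappa(S)$. If $p_\kappa(S)\ge k^32^{-k}$, they all fail with probability at most $\exp(-k^3/2)$. There are only $2^{O(k^2)}$ pairs $(S,\kappa)$. \hfill$\qed$

\pf{Proposition \ref{prop:hard}}
Let $S$ be a $k$-set, listed in some order, and let $\wb$ be the average weight of its vertices. Then
\begin{equation}\label{eq:unlabelled}
\text{$S$ has at most $k\wb/q^{R+1}\le \wb q^{R-1}$ unlabelled vertices.}
\end{equation}
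For $X\subseteq S$ write $\Phi_X=\sum_{v\in X}\Phi_v$ and $Y_X=\sum_{v\in X}Y_v$. A node $\nu$ of even height is \emph{regular} for $S$ if the matrix $(\ip{x}{\Phi_v})_{v\in S,\,x\in U_\nu}$ has linearly independent columns. The left kernel of this matrix is
\[
D_\nu=\{X\subseteq S:\Phi_X\perp U_\nu\}.
\]
If $\nu$ is regular and has height $2s$, then $\dim D_\nu=k-d_{R-s}\le\Delta_{R-s}$. If a leaf $j$ is regular, then so is each $j^{(2s)}$, and $D_j\subseteq D_{j^{(2s)}}$.

A label $\ell$ of kind $A_1$ with leaf $j$ is \emph{good} for $S$ if $j$ is regular, no vertex of kind $C_0$ in $S$ watches $j$, no vertex of $S$ has label $\ell$, and the system
\begin{equation}\label{eq:system}
b(\ell,U_jy;v)=0\qquad(v\in S)
\end{equation}
has a solution $y\in\FF^d$. If a good label is drawn, then the vertex given by the solution dominates $S$ after round 1, and it loses none of these arcs in rounds 2 and 3.

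\begin{prop}\label{prop:good}
Whp every hard set $S$ satisfies $\wb<10q$ and has at least $n/2$ leaves $j$ such that at least a fraction $2^{-\Delta-1}$ of the labels of kind $A_1$ with leaf $j$ are good for $S$.
\end{prop}

Granting this, we count the possible sets of good labels. Condition on $\phi$, $\tau$, the lists $U_\nu$ and the data of all unlabelled vertices. The draws of labels of kind $A_1$ are independent of these. The \emph{record} of a set $S$ with $\wb<10q$ has two parts:
\begin{enumerate}
\item[(i)] for each vertex of $S$, in order, its label if it has one, and the vertex itself otherwise;
\item[(ii)] for each $1\le s\le R$ and each regular node $\nu$ of height $2s$, the linear map that sends $X\in D_\nu$ to the projection of $Y_X$ onto $\bigoplus_{r\le s}F_{r,\nu}$.
\end{enumerate}
Choosing first the kinds, then the labels and then the unlabelled vertices, we see that part (i) has at most
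\[
(3R+1)^k\cdot 2^{2k(1+10q)q^{R+6}}\cdot 2^{10kq^R}\le 2^{25q^{3R+7}}
\]
possible values, over all outcomes of the draws. Part (i) determines the regular nodes and the subspaces $D_\nu\subseteq\FF^k$. Given these, the number of bits needed for part (ii) is at most
\[
\sum_{s=1}^R q^{2R-2s}\cdot\Delta_{R-s}\cdot s\,q^{s+4}\le R^2q^{3R+9}.
\]
Hence there are at most $2^{q^{3R+10}}$ possible records.

The record determines the set of good labels. Indeed, part (i) decides the first three conditions in the definition. For a regular leaf $j$, the system \eqref{eq:system} reads $\ip{U_jy}{\Phi_v}=b(\ell,0;v)$, so it is solvable exactly when $\sum_{v\in X}b(\ell,0;v)=0$ for all $X\in D_j$. This sum is $\ip{Y_X}{\Phi(\ell)}$ plus terms known from part (i). Finally, $\ip{Y_X}{\Phi(\ell)}$ is known from part (ii), because $\Phi(\ell)$ lies in the sum of the spaces $F_{r,j^{(2s)}}$ and $X\in D_{j^{(2s)}}$ for all $s$.

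Suppose that the good labels of a record are as numerous as in Proposition \ref{prop:good}. The probability that none of them is drawn is at most
\[
\exp\left(-\tfrac n2\cdot q^{R+11}2^\Delta\cdot2^{-\Delta-1}\right)=\exp(-q^{3R+11}/4).
\]
A union bound over the records finishes the proof. \hfill$\qed$

\pf{Proposition \ref{prop:good}}
Given $S$ and a leaf $j$, let $\pi_r(j)$ be the number of vertices of kind $C_r$ in $S$ that watch $j$. Let $Z$ be the space of those sets of labelled vertices of $S$ in which every label occurs an even number of times. For a family $\cF$ and $1\le r\le R+1$ put
\[
Z_r(\cF,j)=\{X\in Z:\ Y_X\perp V_i(\cF,j)\text{ for all } r\le i\le R\},
\]
so that $Z_{R+1}(\cF,j)=Z$. We need three facts, which are proved afterwards.

\begin{prop}\label{prop:nullity}
Whp every hard set $S$ has $\dim Z\le 10q^{R+2}$, and for $1\le s\le R$ the family $(P_s\Phi_v)_{v\in S}$ has nullity at most $q^{2R-s+4}+\wb q^{2R-s-1}$.
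\end{prop}

\begin{prop}\label{prop:regular}
Whp the following holds for every $k$-set $S$ with $\wb<10q$. If $(P_s\Phi_v)_{v\in S}$ has nullity at most $\Delta_s/2$ for all $1\le s\le R$, then at least $9n/10$ leaves are regular for $S$.
\end{prop}

\begin{prop}\label{prop:char}
Whp the following holds for every $k$-set $S$, every kind $\kappa$ of family $\cF\in\{A,B\}$ and index $t$, every leaf $j$ and every subspace $\cY\subseteq F$. Put $D=\{X\subseteq S:\Phi_X\perp\cY\}$ and suppose that the numbers $e_r$ of the kind $\kappa$ satisfy
\begin{equation}\label{eq:hyp}
\dim D\le \frac{e_{R+1}}4,\qquad \dim Z_{r+1}(\cF,j)+\sum_{i\le r}\pi_i(j)\le \frac{e_r}4\quad(t\le r\le R).
\end{equation}
Choose a random label $\ell$ of kind $\kappa$ with leaf $j$ and a random $Y\in\cY$. Let $b_v=b(\ell,Y;v)$, and let $I$ be the indicator of the event that no vertex of $S$ has label $\ell$. Then
\begin{enumerate}
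\item[(a)] $\Pr(I=1\text{ and }b_v=0\text{ for all }v\in S)\ge 2^{\dim Z_t(\cF,j)-k-1}$;
\item[(b)] $\EE\bigl[I\prod_{v\in S}(\alpha_v+\gamma_v(-1)^{b_v})\bigr]\ge\frac12\prod_{v\in S}\alpha_v$ whenever $0\le\gamma_v\le\alpha_v$ for all $v$.
\end{enumerate}
\end{prop}

Assume that all three conclusions hold, and let $S$ be hard. A vertex of kind $C_r$ watches a fraction $q^{r-R-1}$ of the leaves. By \eqref{eq:unlabelled}, the average of $\sum_r q^{-r}\pi_r(j)$ over all leaves $j$ is at most $\wb/q^2$. Call $j$ \emph{quiet} if this sum is at most $10\wb/q^2$. At least $9n/10$ leaves are quiet, and each quiet leaf satisfies
\begin{equation}\label{eq:quiet}
\sum_{i\le r}\pi_i(j)\le 10\wb q^{r-2}\qquad(0\le r\le R).
\end{equation}

\hd{The average weight is small.}
Suppose that $\wb\ge10q$, and fix a quiet leaf $j$. Let $t\in\{1,\dots,R\}$ be maximal with
\[
\max\bigl(\wb,\ \dim Z_t(B,j)\bigr)\ge10q^t.
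\]
By maximality, together with $\wb\le q^{R+1}$ and $\dim Z\le10q^{R+2}$, we have $\wb\le10q^{t+1}$ and $\dim Z_{r+1}(B,j)\le10q^{r+2}$ for $t\le r\le R$. We apply Proposition \ref{prop:char} with $\kappa=B_t$ and $\cY=F$. Its hypothesis follows from Proposition \ref{prop:nullity} for $s=R$ and from \eqref{eq:quiet}, because
\[
q^{R+4}+10q^{t+R}\le \tfrac14q^{t+R+6}\qquad\text{and}\qquad 10q^{r+2}+100q^{t+r-1}\le\tfrac14q^{t+r+3}.
\]
A fresh vertex of kind $B_t$ has leaf $j$ with probability $1/n$, and round 2 does not affect it. If $\dim Z_t(B,j)\ge10q^t$, then (a) and \eqref{eq:weights} give
\begin{equation}\label{eq:Bwins}
2^kp_{B_t}(S)\ge\frac1{2n}\,2^{10q^t}\,4^{-q^t}\ge k^3 .
\end{equation}
Otherwise $\wb\ge10q^t$. Put $\theta_v=(w(v)-q^t)/k$. Given its label and vector, and provided that $I=1$, the fresh vertex beats the vertices $v\in S$ after round 3 independently with probabilities
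\[
\frac{1+\theta_v}2+\frac{1-|\theta_v|}2(-1)^{b_v}.
\]
Since $1+\theta_v\ge(1+w(v)/k)(1-q^t/k)$, we get $\prod_v(1+\theta_v)\ge2^{\wb}4^{-q^t}$ from \eqref{eq:weights}. Now (b) gives \eqref{eq:Bwins} again. In both cases $S$ is not hard. Hence $\wb<10q$.

\hd{The spaces $Z_t(A,j)$ are small.}
Let $j$ be any quiet leaf. Suppose that $\dim Z_t(A,j)\ge q^t$ for some $2\le t\le R$, and take the largest such $t$. Then \eqref{eq:hyp} holds for $\kappa=A_t$ and $\cY=F$, because $\dim D\le2q^{R+4}$ and
\begin{equation}\label{eq:Ahyp}
\dim Z_{r+1}(A,j)+\sum_{i\le r}\pi_i(j)\le10q^{r+2}+100q^{r-1}\le\tfrac14q^{r+3}
\end{equation}
for $t\le r\le R$. A fresh vertex of kind $A_t$ with leaf $j$ loses no arc in round 3. In round 2, only $\pi_{t-1}(j)\le100q^{t-2}$ of its arcs to $S$ are at risk. So (a) gives
\[
2^kp_{A_t}(S)\ge\frac1{2n}\,2^{q^t-100q^{t-2}}\ge k^3,
\]
again a contradiction. Thus there is no such $t$, and \eqref{eq:Ahyp} holds for all $1\le r\le R$.

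\hd{Many labels are good.}
As $\wb<10q$, the nullity in Proposition \ref{prop:nullity} is at most $2q^{2R-s+4}\le\Delta_s/2$. By Proposition \ref{prop:regular}, at least $4n/5$ leaves are both regular and quiet. Let $j$ be one of them. By \eqref{eq:quiet} we have $\pi_0(j)\le100/q$, so $\pi_0(j)=0$. Apply Proposition \ref{prop:char} with $\kappa=A_1$ and with $\cY$ the span of $U_j$. Here $D=D_j$ has dimension $\Delta\le q^{R+6}/4$, and the rest of \eqref{eq:hyp} is \eqref{eq:Ahyp}. By (a), a random pair $(\ell,y)$ satisfies $I=1$ and \eqref{eq:system} with probability at least $2^{-k-1}$. Since $j$ is regular, each $\ell$ admits at most one solution $y$. The fraction of good labels with leaf $j$ is therefore at least $2^{d-k-1}=2^{-\Delta-1}$. \hfill$\qed$

\pf{Proposition \ref{prop:nullity}}
We first establish two properties of $\phi$ that hold whp.

\hd{Prefixes of family $B$.}
For each $s\le R$ there are $2^{O(kq^5)}$ different $s$-prefixes of family $B$, and hence $2^{O(k^2q^5)}$ nonempty sets of at most $k$ of them. The vectors $\phi(p)$ of such a set sum to zero with probability $2^{-k^3}$. So whp, for every $s$, any $k$ distinct $s$-prefixes of family $B$ have linearly independent vectors.

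\hd{Prefixes of family $A$.}
Call a set $Q$ of $r$-prefixes of family $A$ \emph{sparse} if at most $10q^2$ of them lie below any one node of height $r-1$. We claim that whp, for all $1\le r\le s\le R$ and all sparse sets $Q$ of $r$-prefixes lying below a single node $\nu$ of height $2s$,
\begin{equation}\label{eq:code}
(P_s\phi(p))_{p\in Q}\text{ has nullity at most }q^{s+3}/2 .
\end{equation}
Such a set has $|Q|\le10q^{2s-r+3}$, and family $A$ has at most $R\,2^{2q^{r+3}}$ different $r$-prefixes. For given $r$ and $s$ there are thus at most $2^{30q^{2s+6}}$ pairs $(\nu,Q)$. Fix one, and let $H$ be the space of dependencies of $(P_{s-1}\phi(p))_{p\in Q}$. Given $H$, the components of the vectors $\phi(p)$ in $F_{r,\nu}$ induce a uniformly random linear map $H\to F_{r,\nu}$. Its kernel is the space of dependencies in \eqref{eq:code}. If $\dim H\le q^{s+4}/2$, this kernel contains $h=\lceil q^{s+3}/2\rceil$ independent vectors with probability at most
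\[
2^{h(\dim H-q^{s+4})}\le2^{-q^{2s+7}/4}.
\]
So whp \eqref{eq:code} holds whenever $\dim H\le q^{s+4}/2$. This condition in turn follows by induction on $s$. For $s=r$ we have $\dim H\le|Q|\le10q^{s+3}$. For $s>r$, split $Q$ among the $q^2$ descendants of $\nu$ of height $2s-2$. The vectors $P_{s-1}\phi(p)$ of different parts lie in different summands of $F$, so $\dim H\le q^2\cdot q^{s+2}/2$. This proves the claim.

\hd{Hard sets have few coincidences.}
Let $S$ be hard and $0\le r\le R$. Call a labelled vertex of $S$ \emph{$r$-marked} if it has kind $A_{r+1}$, or if it has index at most $r$ and shares its $r$-prefix with another vertex of $S$. Let $J$ be a set of $q^{R-1}$ nodes of height $r$, and let $x$ be the number of $r$-marked vertices below the nodes of $J$.

A fresh vertex $u$ of kind $C_r$ has $J_u=J$ with probability at least $n^{-q^{R-1}}\ge2^{-q^R}$. Given this, consider the arcs after round 2. The vertex $u$ beats each unlabelled vertex with probability $\frac12$. Group the labelled vertices of $S$ by the bit of $g_u$ that is used for them in round 1. The groups and the unlabelled vertices behave independently, and a group of $m$ vertices is of one of three sorts.
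\begin{itemize}
\item It consists of vertices of kind $A_{r+1}$ below $J$. Then $u$ dominates it with probability $\frac12(1+2^{-m})\ge(\frac34)^m\ge2^{-m}2^{m/2}$.
\item It consists of $m\ge2$ vertices below $J$ with a common $r$-prefix. Then $u$ dominates it with probability $\frac12\ge2^{-m}2^{m/2}$.
\item It contains none of the $x$ vertices. Then $u$ dominates it with probability $\frac12\ge2^{-m}$.
\end{itemize}
Using \eqref{eq:weights} for round 3, we obtain $2^kp_{C_r}(S)\ge2^{x/2-q^R-2q^{R+1}}$. Since $S$ is hard,
\begin{equation}\label{eq:marked}
x<10q^{R+1}.
\end{equation}
Averaging over $J$ shows that $S$ has at most $10q^{2R-r+2}$ vertices that are $r$-marked. Every member of $Z$ consists of $R$-marked vertices, so $\dim Z\le10q^{R+2}$.

Call a node of height $r$ \emph{crowded} if more than $10q^2$ of the $r$-marked vertices lie below it. By \eqref{eq:marked} there are fewer than $q^{R-1}$ crowded nodes of height $r$. They fit into one set $J$, so fewer than $10q^{R+1}$ of the $r$-marked vertices lie below them.

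\hd{The nullity.}
Fix $1\le s\le R$. Keeping the marks as they are, delete from $S$
\begin{itemize}
\item the vertices of weight at least $q^{s+1}$, of which there are at most $\wb q^{2R-s-1}$;
\item the vertices that are $r$-marked for some $r\ge s$, at most $20q^{2R-s+2}$ in number;
\item for each $r$, the $r$-marked vertices below crowded nodes of height $r$, at most $10(R+1)q^{R+1}$ in total.
\end{itemize}
The remaining set $S'$ consists of labelled vertices of index at most $s$ with distinct $s$-prefixes. Let $X$ be a dependency of $(P_s\Phi_v)_{v\in S'}$. The components in $G_s$ show that $X$ contains no vertex of family $B$.

For $1\le r\le s$ let $X_r$ be the set of $r$-prefixes that occur an odd number of times among the vertices of $X$ of index at most $r$. The map $X\mapsto X_r$ is linear, and the components in the spaces $F_{r,\nu}$ show that $\sum_{p\in X_r}P_s\phi(p)=0$. Let $H_r$ be the space of dependencies $X$ with $X_1=\dots=X_r=\emptyset$. Then $H_0$ is the space of all dependencies, and $H_s=\{\emptyset\}$.

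If $X\in H_{r-1}$, every vertex of $X$ of index at most $r$ is $(r-1)$-marked: either it has kind $A_r$, or its $(r-1)$-prefix occurs at least twice in $X$. Hence $X_r$ is contained in the set $Q_r$ of $r$-prefixes of the $(r-1)$-marked vertices of family $A$ in $S'$. It follows that $H_{r-1}/H_r$ embeds into the space of dependencies of $(P_s\phi(p))_{p\in Q_r}$. The set $Q_r$ is sparse, by the third deletion. Its parts below the $q^{2R-2s}$ nodes of height $2s$ use different summands of $P_sF$, so \eqref{eq:code} gives $\dim(H_{r-1}/H_r)\le q^{2R-s+3}/2$.

Thus $\dim H_0\le Rq^{2R-s+3}/2$. Adding the number of deleted vertices yields the stated bound. \hfill$\qed$

\pf{Proposition \ref{prop:regular}}
Fix $1\le s\le R$, and condition on $\phi$ and on the vectors chosen at nodes of height greater than $2R-2s$. The sequence $(P_s\Phi_v)_{v\in S}$ is determined by the kinds of the vertices of $S$ and by the $s$-prefixes of those of index at most $s$. When $\wb<10q$, the number of possible sequences is therefore at most
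\[
(3R+1)^k\,2^{2k(1+10q)q^{s+3}}\le2^{25q^{2R+s+4}}.
\]
Fix such a sequence with nullity at most $\Delta_s/2$. Say that a node of height $2R-2s$ \emph{fails} if its grandparent is regular but the node itself is not. This depends on $S$ only through the fixed sequence.

No node fails if $d_s=0$. Otherwise, each vector chosen at the node adds to its matrix a column that is uniform in a space of dimension at least $k-\Delta_s/2$. Such a column lies in the span of $i$ earlier ones with probability at most $2^{i-k+\Delta_s/2}$. Summing over $i<d_s$, we find that the node fails with probability at most $2^{-\Delta_s/2}$. The $q^{2s}$ nodes of height $2R-2s$ fail independently. So the probability that more than a fraction $\frac1{10R}$ of them fail is at most
\[
2^{q^{2s}}\,2^{-\Delta_sq^{2s}/(20R)}=2^{q^{2s}-q^{2R+s+5}/(20R)}.
\]
Since $R=o(q)$, whp this happens for no $s$ and no sequence. The root is regular, so every leaf that is not regular lies below a failing node. At most a tenth of the leaves do. \hfill$\qed$

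\pf{Proposition \ref{prop:char}}
We begin with a property of $\phi$, $\tau$ and the bits $g_v$. Fix a kind of family $\cF$ and index $t$, a leaf $j$, a number $t\le r\le R+1$ and strings $a_t,\dots,a_{r-1}$. Let $p$ range over the $M=2^{e_r}$ different $r$-prefixes that extend these data. Consider the functions
\[
\psi(p)=
\begin{cases}
\ip{z}{\phi(p)}+\sum_{v\in K}g_v(p)&\text{if } r\le R,\\[2pt]
\sum_{\ell'\in L}\tau(p,\ell')+\sum_{v\in K}g_v(p)&\text{if } r=R+1,
\end{cases}
\]
where $z\in F$, $K$ is a set of at most $k$ unlabelled vertices, and $L$ is a set of at most $k$ labels. Call $\psi$ \emph{trivial} if $K=\emptyset$ and, in the respective cases, $z\perp V_r(\cF,j)$ or $L=\emptyset$. A trivial function vanishes identically. For a nontrivial one, the values $\psi(p)$ are independent fair bits, apart from at most $k$ exceptions $p\in L$. By Hoeffding's inequality \cite{H}, a sum of at most $M$ independent random signs exceeds $a$ in absolute value with probability at most $2\exp(-a^2/(2M))$. Taking $a=M^{2/3}/2$, we see that
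\begin{equation}\label{eq:bias}
\Bigl|\frac1M\sum_p(-1)^{\psi(p)}\Bigr|\le2^{-e_r/3}
\end{equation}
fails with probability at most $2\exp(-M^{1/3}/8)$. There are $\exp(k^{O(1)})$ choices for all the data above, while $M^{1/3}\ge2^{q^4/3}$ exceeds every fixed power of $k$. So whp \eqref{eq:bias} holds for all nontrivial $\psi$. We assume this from now on.

In the setting of the proposition, write $Z_r=Z_r(\cF,j)$, and for $X\subseteq S$ put
\[
\beta_0(X)=\EE\bigl[(-1)^{\sum_{v\in X}b_v}\bigr],\qquad \beta(X)=\EE\bigl[I\,(-1)^{\sum_{v\in X}b_v}\bigr].
\]
If $X\notin D$, averaging over $Y$ shows that both vanish. Note that $Z_t\subseteq Z\subseteq D$, since $\Phi_X=0$ for $X\in Z$. If $X\in D$, then
\[
\sum_{v\in X}b_v=\sum_{r=t}^{R+1}\psi_r(\ell|_r)
\]
with functions $\psi_r$ of the form above. For $r\le R$ we have $z=Y_X$, and $K$ consists of the vertices of kind $C_r$ in $X$ that watch $j$. For $r=R+1$, the set $K$ consists of the other unlabelled vertices of $X$, and $L$ of the labels occurring an odd number of times in $X$.

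All $\psi_r$ are trivial exactly when $X\in Z_t$, and then $\beta_0(X)=1$. Otherwise let $r$ be maximal with $\psi_r$ nontrivial. Conditioning on $a_t,\dots,a_{r-1}$ and using \eqref{eq:bias} gives $|\beta_0(X)|\le2^{-e_r/3}$. By \eqref{eq:hyp}, at most $2^{e_r/4}$ sets $X\in D$ lead to a given value of $r$. For $r=R+1$ this is the bound on $|D|$. For $r\le R$, such an $X$ is the union of a member of $Z_{r+1}$ and a set of vertices of kinds $C_t,\dots,C_r$ that watch $j$. Finally, $|\beta(X)-\beta_0(X)|\le\Pr(I=0)\le k2^{-e_{R+1}}$. Altogether,
\begin{equation}\label{eq:l1}
\sum_{X\subseteq S}\bigl|\beta(X)-\mathbf 1_{Z_t}(X)\bigr|\le\sum_{r=t}^{R+1}2^{-e_r/12}+k\,2^{-3e_{R+1}/4}\le\frac12 .
\end{equation}
The probability in (a) equals $2^{-k}\sum_X\beta(X)$, which by \eqref{eq:l1} is at least $2^{-k}(|Z_t|-\frac12)\ge2^{-k-1}|Z_t|$. The expectation in (b) equals $\sum_Xc_X\beta(X)$, where $c_X=\prod_{v\in X}\gamma_v\prod_{v\in S\setminus X}\alpha_v$. Since $0\le c_X\le c_\emptyset$ and $\emptyset\in Z_t$, it is at least $c_\emptyset/2$ by \eqref{eq:l1}. \hfill$\qed$

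\pf{Proposition \ref{prop:size}}
From $q^{2R}<q^2k$ we get $q^{3R+11}<q^{14}k^{3/2}$. Also $3R\le q$ and $q=O(\log^2k)$. Hence $N(k)\le2q^{14}k^{3/2}2^k=O\bigl(k^{3/2}(\log k)^{28}\,2^k\bigr)$. \hfill$\qed$

\end{document}
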